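# Vojta's conjecture for rational points implies his general abc conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Vojta's Main Conjecture on rational points is equivalent to his general abc conjecture, which concerns algebraic points of bounded degree and has a discriminant term and truncated counting functions. Both are equivalent to the special case of rational points on iterated blow-ups of projective space over $\mathbb Q$, with no divisor. We also show that the abc conjecture is equivalent to the Main Conjecture for an explicit sequence of rational surfaces.

## 1. Introduction

### 1.1. The problem

Let $X$ be a smooth projective variety over a number field $k$. Let $D$ be a simple normal crossings (snc) divisor and $A$ an ample divisor on $X$. Let $S$ be a finite set of places containing the archimedean ones, and let $\varepsilon>0$ and $r\ge1$. Write $N_S$ for the counting function, $N^{(1)}$ for the truncated counting function, and
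$$d(P)=\frac{\log|\operatorname{disc}k(P)|}{[k(P):\mathbb Q]}.$$

A statement holds for *general* points if it holds outside a proper Zariski closed subset. As in [V98], this subset and all implied constants may depend on all the data except the point.

Each of the following four conjectures asserts that, for all such data and general $P$,
$$h_{K_X+D}(P)\le(*)+\varepsilon h_A(P)+O(1).$$

| Name | Term $(*)$ | Points | Source |
|---|---|---|---|
| (M) | $N_S(D,P)$ | $P\in X(k)$ | Main Conjecture [V87, 3.4.3] |
| (T) | $N^{(1)}(D,P)$ | $P\in X(k)$ | [V98, 2.3] with $r=1$ |
| (M-alg) | $N_S(D,P)+d(P)$ | $[k(P):k]\le r$ | [V98, 2.1]; cf. [V87, 5.2.6] |
| (T-alg) | $N^{(1)}(D,P)+d(P)$ | $[k(P):k]\le r$ | general abc conjecture [V98, 2.3] |

Allowing $X$ to be complete, $D$ to have normal crossings and $A$ to be big gives equivalent statements, by Chow's lemma, resolution and Kodaira's lemma; see [V98, §3].

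Clearly (T-alg) implies the other three, and each of them implies (M). The problem is whether (M) implies the others.

### 1.2. Previous results

* Vojta [V98] proved that (M-alg) implies (T-alg). This circle of implications was extended to Deligne–Mumford stacks by Abramovich and Várilly-Alvarado [AV], and to admissible pairs by Grieve [Gr]. These arguments pass to ramified covers, so they start from a conjecture on algebraic points.
* Vojta [V00] proved that (M) implies the abc conjecture, which is (T) for $\mathbb P^1$ with three points. By Belyi's theorem, abc gives (T) for curves [El, vF]. Vojta's proof needs varieties of unbounded dimension as $\varepsilon\to0$. From one threefold with $D=0$ he obtained abc for $\varepsilon>26$. In that paper he calls (M) "possibly weaker" than (M-alg) for curves.
* Yasufuku [Ya] proved that abc implies (M) for certain multiple blow-ups of $\mathbb P^2$. He also proved that (M) for such surfaces implies abc for triples $(a,1-a,1)$ with $a$ an $S$-unit.

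To my knowledge, it was not known that (M) implies (T) in dimension at least two, or that (M) implies (M-alg) even for curves.

### 1.3. New results

We add two statements to the list.

**(G)** If $Y$ is obtained from some $\mathbb P^n_{\mathbb Q}$ by finitely many blow-ups along smooth centres defined over $\mathbb Q$, then for $A$ ample and $\varepsilon>0$,
$$h_{K_Y}(P)\le\varepsilon h_A(P)+O(1)\quad\text{for general }P\in Y(\mathbb Q).$$

**(Ω)** If $Z$ is a smooth projective variety over $\mathbb Q$, and $\mathcal L$ is a line bundle with a nonzero map $\mathcal L\to(\Omega^1_Z)^{\otimes q}$ for some $q\ge1$, then for $A$ ample and $\varepsilon>0$,
$$h_{\mathcal L}(P)\le\varepsilon h_A(P)+O(1)\quad\text{for general }P\in Z(\mathbb Q).$$

Statement (G) is a special case of (M). It is an inequality for generalized greatest common divisors in the sense of Silverman [Si].

**Theorem A.** *The statements* (G), (M), (T), (M-alg), (T-alg) *and* (Ω) *are equivalent.*

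The theorem is unconditional, though it proves none of the six statements individually. It yields the discriminant term with coefficient exactly $1$. Results that assume the bounded degree conjecture, such as those in [AV, CCPV, Gr], therefore need only (G). So do the Bombieri–Lang conjecture and the abc conjecture for number fields of bounded degree.

For truncation we also control the dimension. In $\mathbb P^1\times\mathbb P^1$, with coordinates $(x,z)$, take the three lines $x=0,1,\infty$. For each of them, blow up $\ell$ times in succession the point where its strict transform meets the total transform of $z=0$. Call the result $Y_\ell$. Let $D_\ell$ be the reduced total transform of the five lines $x=0,1,\infty$ and $z=0,\infty$.

**Theorem B.** *Let $k=\mathbb Q$ and $S=\{\infty\}$.*

1. *If* (M) *holds with $D=0$ on all smooth projective varieties birational to $X\times\mathbb P^2$, then* (T) *holds on $X$.*
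2. *If* (M) *holds on all smooth projective varieties birational to $X\times\mathbb P^1$, then* (T) *holds on $X$.*
3. *The abc conjecture holds if and only if* (M) *holds for $(Y_\ell,D_\ell)$ for every $\ell\ge1$.*

Finally, all of these conjectures follow from a counting estimate.

**Corollary C.** *Suppose that for every smooth projective $\mathbb Q$-rational variety $Y$ with $-K_Y$ big, and every $\varepsilon>0$, there is a dense open $U\subset Y$ with*
$$\#\{Q\in U(\mathbb Q):h_{-K_Y}(Q)\le\log B\}\ll B^{1+\varepsilon}\qquad(B\ge1).$$
*Then* (T-alg) *holds over every number field.*

For ample $-K_Y$ this bound was conjectured by Batyrev and Manin [BM]. The corollary needs its extension to big $-K_Y$.

### 1.4. Method

We start from the key idea of [Ya]. Repeated blow-ups at crossings of the boundary run the Euclidean algorithm on local heights. An auxiliary coordinate, chosen prime by prime, then lets an untruncated inequality detect multiplicities. A related factorization device appears in [V00]. In §3 we do this along arbitrary divisors and prove Theorem B.

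In §4 we deduce (Ω). Heights along a generic sequence of points define a movable curve class. By the algebraicity theorem of Campana and Păun [CP], a failure of (Ω) comes from a rational map to projective space. This contradicts (T) on a model of the target.

In §5 we treat algebraic points. Viewing them as rational points of a symmetric power is classical [AH], as is taking traces of forms on families of zero-cycles [Mu]. To obtain the field discriminant, we first attach to each point an integral basis of its residue field, and a second basis adapted to the archimedean places. The norm of a canonical form is then a tensor whose poles contribute at most the logarithm of that discriminant. Vojta's covering argument finishes the proof in §6.

## 2. Conventions

Varieties are integral and of positive dimension, but need not be geometrically integral. A *rational* variety is one birational over $\mathbb Q$ to a projective space. Heights are absolute and logarithmic, and $h_A\ge1$ for ample $A$. We use Hironaka's theorems and the standard theory of heights [BG].

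For a Cartier divisor $D$ on a projective variety over $\mathbb Q$ and a place $v$ of $\mathbb Q$, let $\lambda_{D,v}$ be a Weil function on $\overline{\mathbb Q}_v$-points. The symbol $O_v(1)$ denotes a function bounded by a constant $c_v$, with $c_v=0$ for almost all $v$. If $x\notin\operatorname{Supp}D$ is a closed point with residue field $L$, then
$$h_D(x)=\frac1{[L:\mathbb Q]}\sum_v\ \sum_{\iota:L\to\overline{\mathbb Q}_v}\lambda_{D,v}(\iota x)+O(1).$$

For effective $D$, choose a projective integral model on which $D$ extends to an effective Cartier divisor. Let $e_{\mathfrak p}$ be the intersection multiplicity of $x$ with $D$ at the prime $\mathfrak p$ of $L$. Then
$$N_S(D,x)=\sum_{\mathfrak p\nmid S}e_{\mathfrak p}\frac{\log \mathrm N\mathfrak p}{[L:\mathbb Q]},\qquad N^{(1)}(D,x)=\sum_{e_{\mathfrak p}>0}\frac{\log \mathrm N\mathfrak p}{[L:\mathbb Q]}.$$
Up to $O(1)$, the function $N^{(1)}$ depends only on $\operatorname{Supp}D$, increases with it, and is at most $h_D$. Omitting the primes above $S$ changes it by $O(1)$.

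We use the following consequence of Kodaira's lemma.

**(H)** If $B$ is big and $M$ is any Cartier divisor, there is a constant $C>0$ such that $h_M\le Ch_B+O(1)$ at general points. In particular, for a dominant rational map $f$, an ample height of $f(P)$ is $O(h_A(P))$ for general $P$.

A sequence of closed points is *generic* if every proper closed subset contains only finitely many of its terms. There are only countably many closed subsets, so every dense set of closed points contains a generic sequence. If the degrees are bounded, $h_A$ tends to infinity along it, by Northcott's theorem.

## 3. Truncation

Write $u^+=\max(u,0)$.

**Lemma 3.1.** *Let $D+B$ be an snc divisor on a smooth projective variety $Y_0$ over $\mathbb Q$. Let $D_i$ be the components of $D$, and let $\ell\ge1$. There is a composition $\rho:Y\to Y_0$ of blow-ups along smooth centres above $D\cap B$ with the following properties, where tildes denote strict transforms.*

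1. *The divisor $\widetilde D+\rho^*B$ is reduced and snc.*
2. $K_Y+\widetilde D\sim\rho^*(K_{Y_0}+D)$.
3. $\lambda_{\widetilde D_i,v}=(\lambda_{D_i,v}-\ell\lambda_{B,v})^++O_v(1)$ *outside $D\cup B$.*

*Proof.* Let $B_1,\dots,B_s$ be the components of $B$. Blow up $D_i\cap B_1$, doing nothing if it is empty, and let $E$ be the exceptional divisor. The total transforms of $D$ and of $B$ each contain $E$ with multiplicity one, and the relative canonical divisor is $E$. So (1) and (2) hold for this blow-up.

The strict transforms of $D_i$ and $B_1$ are disjoint. Hence, up to $O_v(1)$,
$$\lambda_{E,v}=\min(\lambda_{D_i,v},\lambda_{B_1,v}),\qquad\lambda_{\widetilde D_i,v}=(\lambda_{D_i,v}-\lambda_{B_1,v})^+.$$
For all other components, the strict and total transforms agree.

Repeat with the strict transform of $D_i$ and with $B_2,\dots,B_s$ in turn. For $t,t'\ge0$ we have $((u-t)^+-t')^+=(u-t-t')^+$. So this round of blow-ups replaces $\lambda_{D_i,v}$ by $(\lambda_{D_i,v}-\lambda_{B,v})^+$.

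Now replace $D$ by its strict transform and $B$ by its total transform. By (1) we can continue. Perform $\ell$ rounds for each $i$. ∎

**Lemma 3.2.** *Let $\Xi\subsetneq X\times\mathbb A^s$ be closed. There is an integer $J$ with the following property. For general $P\in X(\mathbb Q)$, the set $\Xi$ contains no grid $\{P\}\times I_1\times\dots\times I_s$ with $I_j\subset\mathbb Q$ and $|I_j|=J$.*

*Proof.* Over an affine open $U\subset X$, the set $\Xi$ lies in the zero locus of a nonzero polynomial with coefficients in $\mathcal O(U)$. Take $J$ larger than its degree, and take $P\in U$ where some coefficient is nonzero. ∎

### Proof of Theorem B

Fix $(X,D)$ and $\varepsilon>0$. Choose $\ell$ so large that
$$3h_D/\ell\le(\varepsilon/2)h_A+O(1).$$
Normalize the Weil functions so that, for $P\in(X\setminus D)(\mathbb Q)$, we have $\lambda_{D,\infty}(P)\ge0$ and $\lambda_{D,p}(P)=e_p\log p$ with $e_p\in\mathbb Z_{\ge0}$. Put
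$$t_p=\lceil e_p/\ell\rceil\log p,\qquad t_\infty=\frac{\lambda_{D,\infty}(P)}{\ell},\qquad t=\sum_vt_v,\qquad R=\prod_pp^{\lceil e_p/\ell\rceil}.$$
Then
$$\ell t_v\ge\lambda_{D,v}(P),\qquad t\le h_D(P)+O(1),\qquad t\le N^{(1)}(D,P)+\frac{h_D(P)}\ell+O(1).\tag{3.1}$$

**(1)** Let $F$ be the Hirzebruch surface that completes the total space of $\mathcal O_{\mathbb P^1}(\ell)$. Write points of the total space as $(x:y:z)$, with weights $(1,1,\ell)$. Let $B_0=\{z=0\}$, let $B_\infty$ be the section at infinity, and let $\Phi$ be a fibre. Then
$$-K_F\sim2B_\infty+(\ell+2)\Phi.$$
With $w_v=\log\bigl(|z|_v/\max(|x|_v,|y|_v)^\ell\bigr)$, we may take $\lambda_{B_\infty,v}=w_v^+$ and $\lambda_{B_0,v}=(-w_v)^+$.

Apply Lemma 3.1 to $X\times F$ with the divisors $D\times F$ and $X\times B_0$. This gives a variety $Y$ birational to $X\times\mathbb P^2$. For an integer $J$ to be chosen below, consider the points
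$$b=\bigl(\lceil \exp(t/\ell)\rceil+i:1:jR\bigr),\qquad1\le i,j\le J.$$
They satisfy $w_p\le-t_p$ and $w_\infty\le-t_\infty+\log J$. Consequently
$$h_{B_\infty}(b)=O_J(1),\qquad h_\Phi(b)=\frac t\ell+O_J(1),\qquad h_{-K_F}(b)=\Bigl(1+\frac2\ell\Bigr)t+O_J(1).$$

Let $Q\in Y(\mathbb Q)$ be the lift of $(P,b)$. Lemma 3.1(3) and the first inequality in (3.1) give $h_{\widetilde D}(Q)=O_J(1)$. Lemma 3.1(2) and the rest of (3.1) then give
$$h_{K_Y}(Q)\ge h_{K_X+D}(P)-N^{(1)}(D,P)-\frac3\ell h_D(P)-O_J(1).\tag{3.2}$$

Fix an ample divisor $A_Y$ on $Y$. By (H) and (3.1), we have $h_{A_Y}(Q)\le Ch_A(P)+O_J(1)$ when $Q$ lies outside a proper closed subset. Neither $C$ nor this subset depends on $J$. Apply (M) on $Y$, with no divisor and with $\varepsilon/(2C)$. Outside a proper closed subset that is independent of $J$, we get
$$h_{K_Y}(Q)\le(\varepsilon/2)h_A(P)+O_J(1).$$

Now choose $J$ by Lemma 3.2, applied in the chart $y=1$. For general $P$, at least one of the $J^2$ points $Q$ avoids this subset. Then (3.2) gives (T).

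**(2)** Apply Lemma 3.1 to $X\times\mathbb P^1$ with the divisors $D\times\mathbb P^1$ and $B=X\times\{0\}$. Put $B'=X\times\{\infty\}$. The divisor $D_Y=\widetilde D+\rho^*B+\rho^*B'$ is snc, and $K_Y+D_Y$ is linearly equivalent to the pullback of $K_X+D$.

Let $Q$ be the lift of $(P,jR)$, where $1\le j\le J$. By Lemma 3.1(3) and (3.1), $N_S(\widetilde D,Q)=O(1)$. Hence
$$N_S(D_Y,Q)=\log(jR)+O(1)\le N^{(1)}(D,P)+h_D(P)/\ell+O_J(1).$$
Apply (M) to $(Y,D_Y)$ and choose $J$ exactly as in (1). This gives (T).

**(3)** Take $X=\mathbb P^1$ and $D=[0]+[1]+[\infty]$. Then (T) is the abc conjecture, and the pairs used in (2) are the $(Y_\ell,D_\ell)$. This proves one direction.

Conversely, $K_{Y_\ell}+D_\ell\sim x^*\mathcal O(1)$, and $\operatorname{Supp}D_\ell$ contains $x^{-1}(D)$. Thus $N_S(D_\ell,Q)\ge N^{(1)}(D,x(Q))-O(1)$, and abc gives (M) for $(Y_\ell,D_\ell)$. ∎

**Corollary 3.3.** (G) *implies* (T) *for all smooth projective rational varieties over $\mathbb Q$.*

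*Proof.* Let $Y$ be such a variety. By elimination of indeterminacy, there is a birational morphism $\rho:Y'\to Y$ with $Y'$ as in (G). The divisor $K_{Y'}-\rho^*K_Y$ is effective. So by (H), the inequality (G) holds on $Y$. Now apply Theorem B(1). ∎

## 4. Differential forms

We first treat forms pulled back by a rational map. The argument is a higher-dimensional version of that of Elkies [El].

**Lemma 4.1.** *Assume* (T) *for rational varieties over $\mathbb Q$. Let $Z$ be a smooth projective variety over $\mathbb Q$, and let $g_1,\dots,g_m\in\mathbb Q(Z)$ be algebraically independent, with $m\ge1$. Let $\mathcal L\to\Omega_Z^m$ be a map from a line bundle whose image is generically spanned by $dg_1\wedge\dots\wedge dg_m$. Then for every $\varepsilon>0$,*
$$h_{\mathcal L}(P)\le\varepsilon h_A(P)+O(1)\quad\text{for general }P\in Z(\mathbb Q).$$

*Proof.* Let $\Gamma\subset Z\times\mathbb P^m$ be the closure of the graph of $(g_1,\dots,g_m)$. Over a dense open $W^\circ\subset\mathbb P^m$, it is flat with geometrically reduced fibres. Choose a smooth projective compactification $W$ of $W^\circ$, with snc boundary $E$, to which the morphism $W^\circ\to\operatorname{Hilb}(Z)$ extends.

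The resulting flat family over $W$ has integral generic fibre, so it is integral. Let $Z'$ be its normalization. We have a birational morphism $\rho:Z'\to Z$ and a morphism $f:Z'\to W$ whose fibres have dimension at most $\dim Z-m$. Thus each prime divisor of $Z'$ maps onto $W$ or onto a prime divisor of $W$.

Let $\eta$ be a local generator of $\mathcal L$, viewed as a regular $m$-form on $Z$. Let $\omega$ be a local generator of $\Omega_W^m(E)$. Then $\rho^*\eta=\phi\cdot f^*\omega$ for a nonzero rational function $\phi$. These functions define a Cartier divisor $G$ on $Z'$ with
$$\mathcal O(G)\cong f^*\mathcal O(K_W+E)\otimes\rho^*\mathcal L^{-1}.$$

We claim that $G$ is effective and that its support contains $f^{-1}(E)$. Since $Z'$ is normal, we may check this at the generic point of each prime divisor $F$. There $Z'$ is smooth and $\rho^*\eta$ is regular.

*Case 1: $F\not\subset f^{-1}(E)$.* Then $f$ is smooth at the generic point of $F$. If $F$ dominates $W$, this holds because the generic fibre is normal and the characteristic is zero. Otherwise, the point lies over a generic point of a fibre of $\Gamma\to W^\circ$. There $\Gamma\to W^\circ$ is smooth and the normalization is an isomorphism. So $f^*\omega$ is regular and does not vanish along $F$, and $\operatorname{ord}_F\phi\ge0$.

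*Case 2: $F\subset f^{-1}(E)$.* Then $F$ dominates a component $E_1$ of $E$. Take local coordinates $y_1,\dots,y_m$ with $E_1=\{y_1=0\}$, and take $\omega=y_1^{-1}dy_1\wedge\dots\wedge dy_m$. Write $f^*y_1=ux^e$, where $x$ is an equation of $F$, $u$ is a unit and $e\ge1$. Then
$$x f^*\omega=\Bigl(e\,dx+x\frac{du}u\Bigr)\wedge f^*(dy_2\wedge\dots\wedge dy_m).$$
This form is regular. It does not vanish along $F$, because $F\to E_1$ is generically smooth. Hence $\operatorname{ord}_F\phi\ge1$, and the claim is proved.

A general $P\in Z(\mathbb Q)$ lifts to $Z'(\mathbb Q)$. The claim gives $h_G(P)\ge N^{(1)}(E,f(P))-O(1)$. Therefore
$$h_{\mathcal L}(P)\le h_{K_W+E}(f(P))-N^{(1)}(E,f(P))+O(1).$$
Since $W$ is rational, (T) and (H) finish the proof. ∎

Let $Z$ be a complex projective manifold. A real numerical curve class $\alpha$ is *movable* if it is nonnegative on all effective divisors. The slope of a nonzero torsion-free sheaf is $\mu(\mathcal E)=\alpha(\det\mathcal E)/\operatorname{rk}\mathcal E$. We use two published results, valid for every movable class.

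* **Slope theory** ([GKP]; see [CP, §2]). Torsion-free sheaves have unique Harder–Narasimhan filtrations. The extreme slopes satisfy $\mu_{\max}(\mathcal E^\vee)=-\mu_{\min}(\mathcal E)$, and both are additive under reflexive tensor products. If $\mu_{\min}(\mathcal E)>\mu_{\max}(\mathcal E')$, then $\operatorname{Hom}(\mathcal E,\mathcal E')=0$.
* **Algebraicity** ([CP, Theorem 1.1]). Let $\mathcal F\subset T_Z$ be saturated and closed under the Lie bracket, with $\mu_{\min}(\mathcal F)>0$. Then $\mathcal F$ is algebraic, that is, it is generically the relative tangent sheaf of a dominant rational map.

**Proposition 4.2.** (T) *for rational varieties over $\mathbb Q$ implies* (Ω).

*Proof.* Suppose (Ω) fails. Then there are $\varepsilon>0$ and a generic sequence $P_\nu\in Z(\mathbb Q)$ with $h_{\mathcal L}(P_\nu)>\varepsilon h_A(P_\nu)$. Since $Z$ is smooth and has a rational point, it is geometrically integral.

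*A movable class.* The group $\operatorname{Pic}(Z_{\overline{\mathbb Q}})$ is countable, and $h_M=O(h_A)$ for every $M$ in it. After passing to a subsequence, all the limits
$$\alpha(M)=\lim_\nu\frac{h_M(P_\nu)}{h_A(P_\nu)}$$
exist. The function $\alpha$ is additive. It is Galois invariant because the points are rational, and nonnegative on effective divisors because the sequence is generic.

If $M$ is numerically trivial, then $A+jM$ is ample for every $j\in\mathbb Z$, so $\alpha(M)=0$. The Néron–Severi groups and their effective classes are the same over $\overline{\mathbb Q}$ and over $\mathbb C$. Thus $\alpha$ is a movable class on $Z_{\mathbb C}$, invariant under $\operatorname{Aut}(\mathbb C)$.

*A foliation.* We have $q\,\mu_{\max}(\Omega_Z^1)\ge\alpha(\mathcal L)>0$, so $\mu_{\min}(T_Z)<0$. Let $\mathcal F$ be the largest term of the Harder–Narasimhan filtration of $T_{Z_{\mathbb C}}$ whose graded pieces all have positive slope. It may be zero.

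The Harder–Narasimhan slopes of $T_Z/\mathcal F$ are at most zero, and the last is negative. So $m=\operatorname{rk}(T_Z/\mathcal F)\ge1$, and the line bundle $\mathcal L_0=\det(T_Z/\mathcal F)^\vee\subset\Omega_Z^m$ satisfies
$$\alpha(\mathcal L_0)>0.\tag{4.1}$$

By uniqueness, $\mathcal F$ is stable under $\operatorname{Aut}(\mathbb C)$. So are the subspaces $H^0(\mathcal F(jA))\subset H^0(Z,T_Z(jA))\otimes\mathbb C$. Hence these subspaces, and $\mathcal F$ itself, are defined over $\mathbb Q$.

If $\mathcal F\neq0$, the bracket induces an $\mathcal O$-linear map $\mathcal F\otimes\mathcal F\to T_Z/\mathcal F$. It vanishes because $2\mu_{\min}(\mathcal F)>0\ge\mu_{\max}(T_Z/\mathcal F)$. By the algebraicity theorem, $\mathcal F$ annihilates $m$ functions in $\mathbb C(Z)$ with independent differentials. This is trivially true also when $\mathcal F=0$.

*Descent.* By specializing coefficients, we may take these functions in $\mathbb Q(Z)\otimes k'$ for a number field $k'$. Expand them in a $\mathbb Q$-basis of $k'$. The coefficients lie in $\mathbb Q(Z)$ and are annihilated by $\mathcal F$. Some $m$ of them, say $g_1,\dots,g_m$, have independent differentials.

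Then $\mathcal L_0$ is generically spanned by $dg_1\wedge\dots\wedge dg_m$. Lemma 4.1 gives $\alpha(\mathcal L_0)\le0$, contradicting (4.1). ∎

## 5. The discriminant

For a basis $a=(a_j)$ of a finite field extension, let $a^*=(a_j^*)$ be the dual basis under the trace form.

**Lemma 5.1.** *Let $L$ be a number field of degree $r$, and put $\Delta=|\operatorname{disc}L|$. There are $\mathbb Q$-bases $a$ and $b$ of $L$ such that:*

1. *$a$ is a $\mathbb Z$-basis of $\mathcal O_L$;*
2. *the $b_j$ and $b_j^*$ are $O_r(1)$ under every complex embedding of $L$;*
3. *the $a_j,a_j^*,b_j,b_j^*$ all have height $O_r(1+\log\Delta)$.*

*Proof.* Give $L\otimes\mathbb R=\mathbb R^{r_1}\times\mathbb C^{r_2}$ the supremum norm. The lattice $\mathcal O_L$ has covolume $2^{-r_2}\Delta^{1/2}$ and first minimum at least $1$. By Minkowski's second theorem, its last minimum is $O_r(\Delta^{1/2})$. So it has a basis $a$ with $\|a_j\|\le C\Delta^{1/2}$, where $C=C(r)$. Every vector is then within $rC\Delta^{1/2}$ of the lattice.

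For each signature, fix a real basis $(u_j)$ of $\mathbb R^{r_1}\times\mathbb C^{r_2}$. Fix $\delta>0$ such that every tuple $(b_j)$ with $\|b_j-u_j\|\le\delta$ is a basis. By compactness, these bases and their trace duals are uniformly bounded. With $M=\lceil rC\Delta^{1/2}/\delta\rceil$, we can choose such $b_j$ in $M^{-1}\mathcal O_L$.

This proves (1), (2), and the height bounds for $a$ and $b$. The matrix of conjugates of a dual basis is the inverse transpose of that of the original basis, which gives the remaining bounds. ∎

**Proposition 5.2.** (Ω) *implies* (M-alg) *with $D=0$, over every number field.*

*Proof.* Regard $X$ as a variety over $\mathbb Q$. This does not change its closed points, its canonical class or its absolute heights. Put $n=\dim X$.

Suppose the statement fails. Then there are $\varepsilon>0$, an integer $r$, and a generic sequence of closed points $x_\nu$ with residue fields $L_\nu$ of degree exactly $r$ over $\mathbb Q$, such that
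$$h_{K_X}(x_\nu)>\frac1r\log\Delta_\nu+\varepsilon T_\nu.\tag{5.1}$$
Here $\Delta_\nu=|\operatorname{disc}L_\nu|$ and $T_\nu=h_A(x_\nu)\to\infty$. In particular, $\log\Delta_\nu=O(T_\nu)$. We discard finitely many terms whenever convenient.

**Step 1: a variety with rational points.** Choose bases $a_\nu,b_\nu$ of $L_\nu$ by Lemma 5.1. In $V=X\times_{\mathbb Q}(\mathbb P^r)^4$, consider the closed point
$$\xi_\nu=\bigl(x_\nu,\ (1:a_\nu),\ (1:a_\nu^*),\ (1:b_\nu),\ (1:b_\nu^*)\bigr).$$
It has residue field $L_\nu$ and height $O(T_\nu)$. It defines a rational point $[\xi_\nu]$ of the projective scheme $\operatorname{Hilb}^r(V/\mathbb Q)$.

Let $Z_0$ be a minimal closed subset of this scheme containing $[\xi_\nu]$ for infinitely many $\nu$, and keep only those $\nu$. Then $Z_0$ is irreducible of positive dimension, and the sequence is generic in it. Let $Z\to Z_0$ be a projective resolution. The points lift to a generic sequence $z_\nu\in Z(\mathbb Q)$.

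The universal family over $Z$ is finite and flat of degree $r$, with fibre $\operatorname{Spec}L_\nu$ over $z_\nu$. It is therefore étale over an open set containing all the $z_\nu$. Over that set it is connected, because it has a connected fibre. Being flat over $Z$, it is integral.

Let $Y$ be its normalization. We obtain a finite morphism $\pi:Y\to Z$ of degree $r$ and a morphism $Y\to V$. The map $\pi$ is étale over $z_\nu$, and its fibre there is a single closed point $y_\nu$, which maps to $\xi_\nu$. The projection $\varphi:Y\to X$ is dominant, since its image contains the $x_\nu$.

Let $H_1,\dots,H_4$ be the pullbacks to $Y$ of the four hyperplanes at infinity. Let $a_j,a_j^*,b_j,b_j^*\in\mathbb Q(Y)$ be the corresponding affine coordinates. The function $\operatorname{Tr}_{Y/Z}(a_ia_j^*)$ takes the value $\delta_{ij}$ at every $z_\nu$, so it equals $\delta_{ij}$. Hence $a$ and $a^*$ are dual bases of $\mathbb Q(Y)/\mathbb Q(Z)$. The same holds for $b$ and $b^*$.

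**Step 2: local heights on $Z$.** Let $\gamma:\widetilde Z\to Z$ be the normalization in a Galois closure of $\mathbb Q(Y)/\mathbb Q(Z)$. Let $\tau_1,\dots,\tau_r:\widetilde Z\to Y$ be the $r$ maps over $Z$.

A Cartier divisor $C$ on $Y$ is principal near each fibre of $\pi$, and the norm of a local equation defines $\pi_*C$. So $\gamma^*\pi_*C=\sum_i\tau_i^*C$. Functoriality of Weil functions gives
$$\lambda_{\pi_*C,v}(z_\nu)=\sum_{\iota:L_\nu\to\overline{\mathbb Q}_v}\lambda_{C,v}(\iota y_\nu)+O_v(1),\qquad h_{\pi_*C}(z_\nu)=r\,h_C(y_\nu)+O(1).\tag{5.2}$$

Put $\Theta_i=\pi_*H_i$. For each $H_i$, use the Weil function $\log\max(1,|c_1|_v,\dots,|c_r|_v)$, where the $c_j$ are its affine coordinates. The entries of $a_\nu$ are algebraic integers. The entries of $a_\nu^*$ generate the inverse different, which contains $\mathcal O_{L_\nu}$ and has norm $\Delta_\nu^{-1}$. Together with Lemma 5.1(2), this gives
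$$\begin{aligned}
\sum_p\lambda_{\Theta_1,p}(z_\nu)&=O(1),&\sum_p\lambda_{\Theta_2,p}(z_\nu)&=\log\Delta_\nu+O(1),\\
\lambda_{\Theta_3,\infty}(z_\nu)&=O(1),&\lambda_{\Theta_4,\infty}(z_\nu)&=O(1).
\end{aligned}\tag{5.3}$$

The map $\widetilde Z\to V^r$ induced by the $\tau_i$ is generically finite onto its image, because a reduced finite subscheme is determined by its geometric points. The pullback to $\widetilde Z$ of $\pi_*(\varphi^*A+H_1+\dots+H_4)$ is the pullback of an ample divisor on $V^r$. So this divisor on $Z$ is big. By (5.2) and (H), for an ample divisor $A_Z$ on $Z$,
$$h_{A_Z}(z_\nu)=O(T_\nu).\tag{5.4}$$

**Step 3: the norm of a canonical form.** We have $\Omega^n_{\mathbb Q(Y)}=\mathbb Q(Y)\otimes_{\mathbb Q(Z)}\Omega^n_{\mathbb Q(Z)}$. So a rational $n$-form $\beta$ on $Y$ has a trace and a norm,
$$\operatorname{Tr}\beta=\sum_i\tau_i^*\beta\in\Omega^n_{\mathbb Q(Z)},\qquad\operatorname{Nm}\beta=\prod_i\tau_i^*\beta\in\operatorname{Sym}^r\Omega^n_{\mathbb Q(Z)}.$$
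Let $U\subset Z$ be open. We need two regularity facts.

(i) *If $\beta$ is a regular section of $\pi^*\Omega_Z^n$ over $\pi^{-1}(U)$, then $\operatorname{Nm}\beta$ is regular on $U$.* Its coefficients in a local frame are integral over $\mathcal O_Z$, hence regular.

(ii) *If $\beta$ is a regular form on the smooth locus of $\pi^{-1}(U)$, then $\operatorname{Tr}\beta$ is regular on $U$.* The form $\gamma^*\operatorname{Tr}\beta$ is regular in codimension one. At a general complex point of a divisor, $\gamma$ is given in analytic coordinates by $(u,w_2,w_3,\dots)\mapsto(u^e,w_2,w_3,\dots)$. A coefficient with a pole pulls back to one with a pole of order at least $e$. The factor $u^{e-1}$ from $d(u^e)$ cannot cancel it. So $\operatorname{Tr}\beta$ has no poles on $U$.

Fix a nonzero rational $n$-form $\eta_0$ on $X$, and let $K_X$ denote its divisor. Since $\varphi$ is dominant,
$$\sigma=\operatorname{Nm}(\varphi^*\eta_0)$$
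is a nonzero rational section of $\operatorname{Sym}^r\Omega_Z^n$. Let $\Lambda$ be its divisor: the multiplicity along a prime divisor is the least order of a coefficient of $\sigma$ in a local frame. Since $Z$ is smooth and the characteristic is zero, $\sigma$ defines a nonzero map
$$\mathcal O_Z(\Lambda)\longrightarrow\operatorname{Sym}^r\Omega_Z^n\subset(\Omega_Z^1)^{\otimes nr}.\tag{5.5}$$
Put $R=\pi_*\varphi^*K_X-\Lambda$.

*Claim: $R\le\Theta_2$ outside $\operatorname{Supp}\Theta_1$, and $R\le\Theta_4$ outside $\operatorname{Supp}\Theta_3$.*

Let $z\notin\operatorname{Supp}\Theta_1$ be a closed point. Choose a rational $n$-form $\eta$ on $X$ that generates $\Omega_X^n$ at each point of the finite set $\varphi(\pi^{-1}(z))$, and write $\eta_0=g\eta$. Choose a neighbourhood $U$ of $z$ so small that, on $\pi^{-1}(U)$:

* $\eta$ generates $\varphi^*\Omega_X^n$, so that $\varphi^*g$ is an equation of $\varphi^*K_X$;
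* the functions $a_j$ are regular;
* the divisor $H_2$ has an equation $s$.

By (ii), each $\operatorname{Tr}(a_j\varphi^*\eta)$ is regular on $U$. Duality of the bases gives
$$\varphi^*\eta=\sum_{j=1}^ra_j^*\cdot\pi^*\operatorname{Tr}(a_j\varphi^*\eta).$$
The functions $sa_j^*$ are regular, so $s\,\varphi^*\eta$ is a regular section of $\pi^*\Omega_Z^n$. In the factorization
$$\sigma=\operatorname{Nm}(\varphi^*g/s)\cdot\operatorname{Nm}(s\,\varphi^*\eta),$$
the second factor is regular on $U$ by (i). The first has divisor $\pi_*\varphi^*K_X-\Theta_2$ on $U$. Thus $R\le\Theta_2$ on $U$. The same argument with $b$ and $b^*$ proves the other half of the claim.

**Step 4: the contradiction.** By the claim, there is an integer $c\ge0$ such that, on all of $Z$,
$$R\le\Theta_2+c\,\Theta_1\qquad\text{and}\qquad R\le\Theta_4+c\,\Theta_3.$$
Use the first inequality at the finite places and the second at the infinite place. Then (5.3) gives
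$$h_R(z_\nu)\le\log\Delta_\nu+O(1).$$
By (5.2) and (5.1),
$$h_\Lambda(z_\nu)\ge r\,h_{K_X}(x_\nu)-\log\Delta_\nu-O(1)\ge r\varepsilon T_\nu-O(1).$$

On the other hand, (Ω) applies to (5.5). Together with (5.4), it gives $\limsup_\nu h_\Lambda(z_\nu)/T_\nu\le0$. This is a contradiction. ∎

## 6. Proofs of Theorem A and Corollary C

The remaining implication is Vojta's covering argument [V98, §3]. We give it in the form we need.

**Proposition 6.1.** (M-alg) *with $D=0$ implies* (T-alg).

*Proof.* Put $n=\dim X$. By Bertini's theorem, choose a very ample snc divisor $D_0\ge D$, and $D_1,\dots,D_n\in|D_0|$ such that $D^*=D_0+\dots+D_n$ is snc. Then $D_0\cap\dots\cap D_n=\emptyset$. Since
$$N^{(1)}(D^*,P)\le N^{(1)}(D,P)+h_{D^*-D}(P)+O(1),$$
it suffices to prove (T-alg) for $D^*$.

Choose functions $f_i$ with divisors $D_i-D_0$, and fix $e\ge1$. Let $\pi:X'\to X$ be a smooth projective model of a field $k(X)(f_1^{1/e},\dots,f_n^{1/e})$ on which $D'=(\pi^*D^*)_{\mathrm{red}}$ is snc.

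Along any prime divisor of $X'$, the multiplicities of the $\pi^*D_i$ are congruent modulo $e$, and one of them is zero. Hence $eD'\le\pi^*D^*$. Pulling back logarithmic forms shows that $K_{X'}+D'-\pi^*(K_X+D^*)$ is linearly equivalent to an effective divisor. So for general $P$, and $P'$ above it,
$$h_{K_X+D^*}(P)\le h_{K_{X'}}(P')+h_{D^*}(P)/e+O(1).$$

The extension $k(P')/k(P)$ is generated by $e$-th roots of the $f_i(P)$, so its degree is at most $e^n$. Away from a fixed finite set of rational primes, it is tame, and it ramifies only at primes $\mathfrak p$ where $P$ meets $D^*$. Each such prime contributes at most $\log\mathrm N\mathfrak p/[k(P):\mathbb Q]$ to $d(P')-d(P)$. The fixed set contributes $O(1)$, because the degrees are bounded. Thus
$$d(P')\le d(P)+N^{(1)}(D^*,P)+O(1).$$

Choose $e$ so large that $h_{D^*}/e\le(\varepsilon/2)h_A+O(1)$. Since $\pi^*A$ is big, the hypothesis on $X'$ and (H) give
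$$h_{K_{X'}}(P')\le d(P')+(\varepsilon/2)h_A(P)+O(1)$$
for general $P$ of bounded degree. The last three displayed inequalities give (T-alg). ∎

**Proof of Theorem A.** Corollary 3.3 and Proposition 4.2 show that (G) implies (Ω). Propositions 5.2 and 6.1 show that (Ω) implies (T-alg). Finally, (T-alg) implies (T) and (M-alg), each of these implies (M), and (M) implies (G). ∎

**Proof of Corollary C.** By Theorem A, it suffices to prove the inequality (G) on each smooth projective rational variety $X$ over $\mathbb Q$.

Choose a very ample $A$ with $A-K_X$ ample. Let $\pi:Y\to X$ be the projective completion of the total space of $\mathcal O(A)$, and let $\Sigma$ be the section at infinity. Then $Y$ is rational and
$$-K_Y\sim2\Sigma+\pi^*(A-K_X).$$
For small rational $\delta>0$, the divisor $\delta\Sigma+\pi^*(A-K_X)$ is ample. Hence $-K_Y$ is big.

Let $P\in X(\mathbb Q)$ have coprime integer coordinates $x_i$ in the embedding given by $A$, and put $H=\max|x_i|$. The fibre over $P$ contains the points $(x_0:\dots:x_m:z)$ with $z\in\mathbb Z$ and $|z|\le H$. At these points, the Weil function $\log^+(|z|_v/\max_i|x_i|_v)$ of $\Sigma$ vanishes for every $v$. So they have anticanonical height $\log H-h_{K_X}(P)+O(1)$.

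For general $P$, all but a bounded number of these $2H+1$ points lie in $U$. For large $H$, the hypothesis therefore gives
$$H\ll\max\bigl(1,\ H\exp(-h_{K_X}(P))\bigr)^{1+\varepsilon}.$$
It follows that $h_{K_X}(P)\le\varepsilon\log H+O(1)$. ∎
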